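\documentclass[11pt,reqno]{amsart}

\usepackage{amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\bet}{\beta^{(2)}}
\newcommand{\topdf}{\texorpdfstring}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[The first $L^2$-Betti number is zero or infinite]{The first $L^2$-Betti number of a separable operator algebra is zero or infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

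\begin{abstract}
We show that the first $L^2$-Betti number, in the sense of Connes and Shlyakhtenko, of a finite von Neumann algebra with separable predual is either zero or infinite. The same is true of separable tracial $C^*$-algebras and of the $\ell^1$-algebras of countable groups. It follows that the equality between the first $L^2$-Betti number of a countable group and that of its von Neumann algebra fails whenever the former is positive and finite.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $N$ be a von Neumann algebra with a faithful normal tracial state $\tau$. By a \emph{tracial algebra} we mean a unital complex $*$-algebra $A$ together with a unital $*$-homomorphism $\iota:A\to N$ whose image is weakly dense. For example $N$ itself is a tracial algebra, and so is any unital $C^*$-algebra with a tracial state, through the GNS construction. Write $A^e=A\otimes A^{\op}$ for the algebraic tensor product over $\C$ and $M=N\bar{\otimes}N^{\op}$ for the von Neumann tensor product. Connes and Shlyakhtenko \cite{cs} define the \emph{$L^2$-Betti numbers} of $A$ as
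\begin{equation}\label{intro:betti}
\bet_n(A)=\dim_M\Tor_n^{A^e}(M,A)\in[0,\infty],
\end{equation}
where $\dim_M$ is L\"uck's dimension function. They show that if $G$ is a discrete group, then $\bet_n(\C[G])$ is the usual $L^2$-Betti number $\bet_n(G)$, and that if $p$ is a nonzero projection in a $\mathrm{II}_1$ factor $N$, then
\begin{equation}\label{intro:compress}
\bet_n(pNp)=\tau(p)^{-2}\bet_n(N).
\end{equation}
The basic problem raised by their work is whether these numbers survive the passage from $\C[G]$ to the group von Neumann algebra $LG$, and in the first place whether
\begin{equation}\label{intro:question}
\bet_1(LG)=\bet_1(G).
\end{equation}
More generally, one would like to know whether $\bet_1$ takes a finite, nonzero value on any $\mathrm{II}_1$ factor with separable predual. By \eqref{intro:compress} it cannot do so on a factor whose fundamental group is nontrivial. We prove that it never does, and that the obstruction is already present for much smaller completions (see Theorem \ref{thm:main}).

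\begin{thm}\label{thm:intro}
Let $A$ be one of the following tracial algebras.
\begin{itemize}
\item[i)] A von Neumann algebra with separable predual and a faithful normal tracial state.
\item[ii)] A separable unital $C^*$-algebra with a tracial state.
\item[iii)] The algebra $\ell^1(G)\subset LG$ of a countable group $G$.
\end{itemize}
Then $\bet_1(A)=0$ or $\bet_1(A)=\infty$.
\end{thm}

Completeness is essential here, since the group algebra of the free group on $n\ge 2$ generators has first $L^2$-Betti number $n-1$. The theorem answers question \eqref{intro:question} negatively for all the groups for which it predicts a finite, nonzero value (see Corollary \ref{cor:groups}).

\begin{cor}\label{cor:intro}
Let $G$ be a countable group with $0<\bet_1(G)<\infty$. Let $A$ be any of the algebras $\ell^1(G)$, $C^*(G)$, $C^*_\red(G)$ and $LG$, with its canonical trace. Then $\bet_1(A)\neq\bet_1(G)$.
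\end{cor}

Thom \cite{thom} expressed the numbers \eqref{intro:betti} in terms of Hochschild cohomology with coefficients in the ring $\cU$ of operators affiliated with $M$. In particular $\bet_1(A)$ vanishes if and only if every derivation $A\to\cU$ is inner. He also proved that the $L^2$-Betti numbers of a von Neumann algebra with diffuse center are zero. When $N$ is a factor, we can describe the second alternative of Theorem \ref{thm:intro} in the language of derivations (see Theorem \ref{thm:cantor}).

\begin{thm}\label{thm:intro2}
Let $A$ be as in Theorem \ref{thm:intro} and assume that $N$ is a factor. Then exactly one of the following holds.
\begin{itemize}
\item[a)] Every derivation $A\to\cU$ is inner.
\item[b)] There is a subset $X\subset A$, homeomorphic in the norm topology to the Cantor set, such that every function $X\to\cU$ extends to a derivation $A\to\cU$.
\end{itemize}
\end{thm}

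The closest earlier results concern a different invariant. Alekseev and Kyed \cite{ak} introduced a \emph{continuous} first $L^2$-cohomology, in which one considers only those derivations that are continuous from the norm topology to the measure topology. Alekseev \cite{al} showed that it vanishes for the free group factors, and Popa and Vaes \cite{pv} that it vanishes for all $\mathrm{II}_1$ factors. By itself this puts no restriction on $\bet_1$, whose definition involves no continuity.

The proof of Theorem \ref{thm:intro} has two steps. The first connects the two invariants: if $\bet_1(A)$ is finite, then every derivation $A\to\cU$ is continuous. The reason is that a derivation is then determined by countably many of its values, by means of finite algebraic identities, so that its graph is an analytic set. This is modelled on the classical proof that an analytic subspace of finite codimension in a separable Banach space is closed.

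The second step extends the theorem of Popa and Vaes to arbitrary tracial $C^*$-algebras and to $\ell^1(G)$. We take from \cite{pv} the idea of showing that a derivation which is not inner grows along long products of unitaries. In \cite{pv} the products are built using free independence in an ultrapower of the factor, which is not available in our generality. We use instead a random walk, along which a harmonic cocycle is a martingale; for Hilbert space valued cocycles this is a familiar device (see for example \cite{eo}). The outcome is that a group cocycle with values in $\cU$ which is bounded in measure is a coboundary. This is an analogue of a theorem of Moore and Schmidt in ergodic theory \cite{ms}.

We point out that Theorem \ref{thm:intro} does not say which of the two values is taken by a given algebra, and that we prove nothing about $\bet_n$ for $n\geq 2$.

Here is an outline of the paper. Section \ref{sec:affil} collects what we need about affiliated operators. In Section \ref{sec:omega} we introduce the module $\Omega$ which represents derivations into $\cU$, and relate its dimension to $\bet_1(A)$. Section \ref{sec:tight} is about cocycles which are bounded in measure; its main results are Theorem \ref{thm:tight} and Corollary \ref{cor:cont}. Automatic continuity is proved in Section \ref{sec:auto} (Proposition \ref{prop:auto}). There we also deduce Corollary \ref{cor:infinite}, by which $\Omega$ remains infinite dimensional modulo any countably generated submodule as soon as $\bet_1(A)\ne0$. In Section \ref{sec:generic} we show that if in addition $N$ is a factor, then generic elements have linearly independent differentials. The results stated above are proved in Section \ref{sec:main}.

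\section{Affiliated operators}\label{sec:affil}

In this section $M$ is any von Neumann algebra with a faithful normal tracial state $\tau$, and $\cU$ is the $*$-algebra of closed, densely defined operators affiliated with $M$. We also write $\tau$ for the unnormalized trace on matrices over $M$. Modules are left modules, and the elements of $\cU^m$ are rows.

\subsection{Modules and dimension}\label{subsec:dim}

The ring $\cU$ is $*$-regular, and so are its matrix rings. Thus every matrix $a$ over $\cU$ has a partial inverse $a^+$, such that $aa^+$ and $a^+a$ are the left and right support projections of $a$ and $a^+aa^+=a^+$. In particular each finitely generated submodule of $\cU^m$ is of the form $\cU^mp$ for a unique projection $p\in M_m(M)$. Moreover $\cU$ is self-injective \cite{berb}: a linear map from a submodule of a module $E$ to $\cU$ extends to $E$.

Every $\cU$-module $E$ has a dimension $\dim E\in[0,\infty]$, which is the supremum of the dimensions of its finitely generated projective submodules. We have $\dim\cU^mp=\tau(p)$. Dimension is additive on short exact sequences, and the dimension of a directed union of submodules is the supremum of their dimensions. The ring $\cU$ is flat over $M$, and $\dim(\cU\otimes_MF)=\dim_MF$ for every $M$-module $F$. For these facts see \cite{reich} and \cite[Chapter 8]{luck}. Observe that a nonzero left ideal of $\cU$ has positive dimension, because $\tau$ is faithful.

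If $\omega$ is an element of a module, we put
\[
\rk(\omega)=\dim \cU\omega\in[0,1].
\]
For $v\in\cU^m$ this is the trace of the left support of $v$; hence $\rk(v)=\rk(vv^*)$.

\begin{lem}\label{lem:dim}
Let $E$ be a $\cU$-module.
\begin{itemize}
\item[i)] If $\omega\in E$ then
\[
\rk(\omega)=\inf\{1-\tau(p): p\in M\text{ a projection},\ p\omega=0\}.
\]
Moreover $\rk(\omega)=1$ if and only if the annihilator of $\omega$ is zero.
\item[ii)] A submodule $F\subset E$ has dimension zero if and only if every linear map $E\to\cU$ vanishes on $F$.
\end{itemize}
\end{lem}
\begin{proof}
Let $I$ be the annihilator of $\omega$. Then $\rk(\omega)=1-\dim I$, and $I$ is the directed union of the ideals $\cU p$ with $p\in I$ a projection. This gives i). If $\dim F=0$ and $f:E\to\cU$ is linear, then $f(F)$ is a left ideal of dimension zero, so it is zero. If $\dim F>0$, then $F$ contains a nonzero finitely generated projective module. The latter admits a nonzero linear map to $\cU$, which extends to $E$ by self-injectivity.
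\end{proof}

\begin{lem}\label{lem:rows}
Let $E$ be a $\cU$-module generated by $m$ elements. Then there are a projection $q\in M_m(M)$ and a linear surjection $f:E\to\cU^mq$ such that $\tau(q)=\dim E$ and $\rk(f(\omega))=\rk(\omega)$ for all $\omega\in E$.
\end{lem}
\begin{proof}
Write $E=\cU^m/K$. The projections $p'$ with $\cU^mp'\subset K$ form a directed set; let $p$ be its supremum. Then $K\subset\cU^mp$, and $\dim K=\tau(p)$ because $\tau$ is normal. Put $q=1-p$. Right multiplication by $q$ induces a surjection $f:E\to\cU^mq$ whose kernel $\cU^mp/K$ has dimension zero. Both assertions follow from additivity.
\end{proof}

\subsection{The measure topology}\label{subsec:measure}

For $\xi\in\cU$ and $r\ge0$ put
\[
\lambda_r(\xi)=\tau\big(1_{(r,\infty)}(|\xi|)\big).
\]
Then $\lambda_r(\xi)\to0$ as $r\to\infty$, and $\rk(\xi)=\lambda_0(\xi)=\sup_{r>0}\lambda_r(\xi)$. If $\eta\in\cU$ and $a,b\in M$ are contractions, then (see \cite{fk})
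\begin{equation}\label{eq:lambda}
\lambda_{r+s}(\xi+\eta)\le\lambda_r(\xi)+\lambda_s(\eta),\qquad \lambda_r(a\xi b)\le\lambda_r(\xi).
\end{equation}
A sequence $\xi_n$ converges to $\xi$ \emph{in measure} if $\lambda_r(\xi_n-\xi)\to0$ for every $r>0$. With the corresponding topology, $\cU$ is a completely metrizable topological $*$-algebra in which $M$ is dense \cite{nelson}. The inclusion $L^2(M)\subset\cU$ is continuous, by Chebyshev's inequality. Hence $\cU$ is a Polish space if $L^2(M)$ is separable. From \eqref{eq:lambda} we get $\lambda_r(\xi)\le\rk(\xi_n)+\lambda_r(\xi-\xi_n)$. Thus $\rk$ is lower semicontinuous on $\cU$, and therefore also on $\cU^m$.

We call a subset $T\subset\cU$ \emph{tight}, or bounded in measure, if
\[
\lim_{r\to\infty}\ \sup_{\xi\in T}\lambda_r(\xi)=0.
\]
By \eqref{eq:lambda}, tightness is preserved by sums and by multiplication on either side by contractions of $M$.

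\section{\topdf{$L^2$}{L2}-homology and derivations}\label{sec:omega}

Let $\iota:A\to N$ be a tracial algebra and let $M=N\bar\otimes N^{\op}$, with the product trace. For $x\in A$ put
\[
\ell(x)=\iota(x)\otimes1,\qquad \rho(x)=1\otimes\iota(x)^{\op}.
\]
Thus $\ell$ is a homomorphism, $\rho$ is an antihomomorphism, and their images commute. A \emph{derivation} is a $\C$-linear map $\delta:A\to\cU$ such that
\[
\delta(xy)=\ell(x)\delta(y)+\rho(y)\delta(x).
\]
It is \emph{inner} if there is $\zeta\in\cU$ with $\delta(x)=(\ell(x)-\rho(x))\zeta$ for all $x$. We use the same terms for maps defined on a unital subalgebra of $A$.

Since $\cU$ is flat over $M$, we have $\bet_1(A)=\dim\Tor_1^{A^e}(\cU,A)$. By the bar resolution, this $\Tor$ module is the homology in the middle of the complex of $\cU$-modules
\begin{gather*}
\cU\otimes A\otimes A\overset{b_2}\longrightarrow\cU\otimes A\overset{b_1}\longrightarrow\cU,\\
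b_2(t\otimes x\otimes y)=t\ell(x)\otimes y-t\otimes xy+t\rho(y)\otimes x,\\
b_1(t\otimes x)=t(\ell(x)-\rho(x)).
\end{gather*}
Here all tensor products are algebraic and over $\C$. Put $\Omega=\coker b_2$, and write $dx\in\Omega$ for the class of $1\otimes x$. Let $\partial:\Omega\to\cU$ be the map induced by $b_1$, and let $H=\ker\partial$. Then
\begin{equation}\label{eq:betti}
\bet_1(A)=\dim H,\qquad \dim H\le\dim\Omega\le\dim H+1.
\end{equation}
The relations which define $\Omega$ say that $d$ is $\C$-linear and satisfies the Leibniz rule. Hence there is a bijection $\delta\mapsto f_\delta$ between derivations $A\to\cU$ and $\cU$-linear maps $\Omega\to\cU$, determined by
\[
f_\delta(dx)=\delta(x).
\]
For a subset $C\subset A$, let $\Omega_C\subset\Omega$ be the submodule generated by $\{dx:x\in C\}$.

\begin{lem}\label{lem:inner}
Let $B\subset A$ be a unital subalgebra. Then $\dim(H\cap\Omega_B)=0$ if and only if every derivation $A\to\cU$ restricts to an inner derivation of $B$. In particular (cf. \cite{thom}) $\bet_1(A)=0$ if and only if every derivation $A\to\cU$ is inner.
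\end{lem}
\begin{proof}
By Lemma \ref{lem:dim} ii), it is enough to see that $\delta$ is inner on $B$ if and only if $f_\delta$ vanishes on $H\cap\Omega_B$. If $\delta$ is implemented on $B$ by $\zeta$, then $f_\delta(\omega)=\partial(\omega)\zeta$ for all $\omega\in\Omega_B$, and this is zero when $\omega\in H$. Conversely, if $f_\delta$ vanishes on $H\cap\Omega_B$, then it induces a linear map from the left ideal $\partial(\Omega_B)$ to $\cU$. By self-injectivity this map is right multiplication by some $\zeta\in\cU$, and then $\delta(x)=\partial(dx)\zeta$ for $x\in B$.
\end{proof}

\section{Tight cocycles}\label{sec:tight}

\subsection{Group cocycles}

Let $M$ and $\cU$ be as in Section \ref{sec:affil}. Let $\Gamma$ be a group and $\pi$ a homomorphism from $\Gamma$ to the unitary group of $M$. A \emph{cocycle} is a map $c:\Gamma\to\cU$ with $c(gh)=c(g)+\pi(g)c(h)$. It is a \emph{coboundary} if $c(g)=(\pi(g)-1)\zeta$ for some $\zeta\in\cU$, and it is \emph{tight} if its range is. Coboundaries are tight, by \eqref{eq:lambda}. Cocycles with values in a ring of affiliated operators were studied by Peterson and Thom \cite{pt}, and we use regularity and self-injectivity in the way they do.

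\begin{lem}\label{lem:harmonic}
Let $g_1,\dots,g_k$ generate $\Gamma$, and let $c:\Gamma\to\cU$ be a tight cocycle such that
\begin{equation}\label{eq:harmonic}
\sum_{i=1}^k\big(c(g_i)+c(g_i^{-1})\big)=0.
\end{equation}
Then $c=0$.
\end{lem}
\begin{proof}
Assume first that $c(g_1),\dots,c(g_k)\in M$. Then $c$ takes values in $M$. Let $s_1,s_2,\dots$ be independent random elements, each chosen uniformly from the list $g_1,g_1^{-1},\dots,g_k,g_k^{-1}$, and write $\E$ for the expectation. Put
\[
K=\max_i\|c(g_i^{\pm1})\|,\qquad \sigma^2=\E\,\|c(s_1)\|_2^2\le K^2.
\]
Let $X_0=0$, $X_n=c(s_1\cdots s_n)$ and $Y_n=X_n^*X_n$. By the cocycle identity,
\[
X_{n+1}=X_n+D_n,\qquad D_n=\pi(s_1\cdots s_n)c(s_{n+1}).
\]
We have $\|D_n\|\le K$, and by \eqref{eq:harmonic} the conditional expectation of $D_n$ given $s_1,\dots,s_n$ is zero. Write
\[
Y_{n+1}=Y_n+L_n+Q_n,\qquad L_n=X_n^*D_n+D_n^*X_n,\qquad Q_n=D_n^*D_n.
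\]
The conditional expectation of $L_n$ is also zero, so $\E\,\tau(L_n)=\E\,\tau(Y_nL_n)=0$. Since $\E\,\tau(Q_n)=\sigma^2$, we obtain
\begin{equation}\label{eq:second}
\E\,\tau(Y_n)=n\sigma^2.
\end{equation}
Next we expand
\[
\tau(Y_{n+1}^2)=\tau(Y_n^2)+2\tau(Y_nL_n)+2\tau(Y_nQ_n)+\|L_n+Q_n\|_2^2.
\]
Here $\tau(Y_nQ_n)\le K^2\tau(Y_n)$ and $\|L_n+Q_n\|_2^2\le 8K^2\tau(Y_n)+2K^4$. Using \eqref{eq:second} we get $\E\,\tau(Y_{n+1}^2)\le\E\,\tau(Y_n^2)+(10n+2)K^4$, whence
\begin{equation}\label{eq:fourth}
\E\,\tau(Y_n^2)\le5K^4n^2.
\end{equation}
Let $\epsilon>0$. By tightness there is $r$ such that $\lambda_r(c(g))\le\epsilon$ for all $g\in\Gamma$. Splitting $Y_n$ along the projection $1_{(r,\infty)}(|X_n|)$ and applying the Cauchy--Schwarz inequality, we find
\[
\tau(Y_n)\le r^2+\epsilon^{1/2}\,\tau(Y_n^2)^{1/2}.
\]
Take expectations. By \eqref{eq:second} and \eqref{eq:fourth},
\[
n\sigma^2\le r^2+(5\epsilon)^{1/2}K^2n.
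\]
Letting $n\to\infty$ and then $\epsilon\to0$, we conclude that $\sigma=0$. Thus $c$ vanishes on the generators, and so $c=0$.

In the general case put $h=\sum_ic(g_i)^*c(g_i)$ and $e_n=1_{[0,n]}(h)$. Then $g\mapsto c(g)e_n$ is a tight cocycle which satisfies \eqref{eq:harmonic}, and $c(g_i)e_n\in M$ for all $i$. Hence $c(g)e_n=0$ for all $g$ and $n$. As $e_n\to1$ in measure, $c=0$.
\end{proof}

\begin{thm}\label{thm:tight}
Let $\Gamma$ be any group. Then every tight cocycle $c:\Gamma\to\cU$ is a coboundary.
\end{thm}
\begin{proof}
Suppose first that $\Gamma$ is generated by $g_1,\dots,g_k$. Let $a$ be the column with entries $\pi(g_i)-1$, and for a cocycle $b$ let $v(b)$ be the column with entries $b(g_i)$. Because $b(g^{-1})=-\pi(g)^*b(g)$, we have
\[
\sum_{i=1}^k\big(b(g_i)+b(g_i^{-1})\big)=-a^*v(b).
\]
Put $\zeta=a^+v(c)\in\cU$ and $b(g)=c(g)-(\pi(g)-1)\zeta$. Then $b$ is a tight cocycle and $a^*v(b)=a^*(1-aa^+)v(c)=0$. Hence $b=0$, by Lemma \ref{lem:harmonic}.

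Now let $\Gamma$ be arbitrary, and let $I\subset\cU$ be the left ideal generated by the elements $\pi(g)-1$. By the previous paragraph, $c$ is a coboundary on each finitely generated subgroup. Therefore
\[
\sum_it_i(\pi(g_i)-1)\mapsto\sum_it_ic(g_i)
\]
is a well-defined linear map $I\to\cU$. By self-injectivity it is right multiplication by some $\zeta\in\cU$, and then $c(g)=(\pi(g)-1)\zeta$ for all $g$.
\end{proof}

\subsection{Continuous derivations}

We return to the setting of Section \ref{sec:omega}. When $B=N$ is a $\mathrm{II}_1$ factor, the following corollary is the theorem of Popa and Vaes \cite{pv}.

\begin{cor}\label{cor:cont}
Let $B\subset A$ be a unital $*$-subalgebra which is either a $C^*$-algebra or the $\ell^1$-algebra of a group. Then every derivation $\delta:B\to\cU$ which is continuous from the norm topology to the measure topology is inner.
\end{cor}
\begin{proof}
Let $\Gamma$ be the unitary group of $B$ in the first case, and the given group in the second. In either case $\Gamma$ consists of unitaries of norm one and spans a dense subspace of $B$. For $u\in\Gamma$ put
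\[
\pi(u)=\ell(u)\rho(u^{-1}),\qquad c(u)=\rho(u^{-1})\delta(u).
\]
Then $\pi$ is a homomorphism to the unitary group of $M$, and
\[
c(uv)=\rho(u^{-1})\rho(v^{-1})\big(\ell(u)\delta(v)+\rho(v)\delta(u)\big)=\pi(u)c(v)+c(u).
\]
Given $\epsilon>0$, continuity provides $r>0$ such that $\lambda_1(\delta(x))\le\epsilon$ whenever $\|x\|\le1/r$. Then $\lambda_r(c(u))\le\lambda_1(\delta(u/r))\le\epsilon$ for all $u\in\Gamma$. So $c$ is tight, and by Theorem \ref{thm:tight} there is $\zeta\in\cU$ with $c(u)=(\pi(u)-1)\zeta$. This means that $\delta(u)=(\ell(u)-\rho(u))\zeta$ for $u\in\Gamma$. The identity extends to $B$ by linearity and continuity.
\end{proof}

\section{Automatic continuity}\label{sec:auto}

From here on, $A$ is one of the algebras i), ii), iii) of Theorem \ref{thm:intro}. In each case $L^2(M)$ is separable, so $\cU$ is Polish. We say that $B\subset A$ is a \emph{test subalgebra} if, in case i), it is a norm separable $C^*$-subalgebra containing the unit, or if, in cases ii) and iii), it is $A$ itself. Thus a test subalgebra is a separable Banach space, Corollary \ref{cor:cont} applies to it, and every countable subset of $A$ lies in one.

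\subsection{Analytic sets}\label{subsec:analytic}

A subset of a standard Borel space is \emph{analytic} if it is the image of a Borel set under a Borel map between standard Borel spaces. We shall use the following classical results; the numbers refer to \cite{kechris}.
\begin{itemize}
\item[(D1)] Analytic sets are stable under countable unions, countable intersections, and images and preimages by Borel maps (14.4). Analytic subsets of Polish spaces have the Baire property (21.6).
\item[(D2)] A map between standard Borel spaces whose graph is analytic is Borel (14.12). A Borel homomorphism between Polish groups is continuous (9.10).
\item[(D3)] (Kuratowski--Ulam) Let $Y$ and $Z$ be Polish spaces and let $E\subset Y\times Z$ have the Baire property. If the section $E_y\subset Z$ is meager for all $y$ outside a meager set, then $E$ is meager (8.41).
\item[(D4)] (Mycielski) Let $Y$ be a nonempty Polish space without isolated points, and let $R_k\subset Y^k$ be meager for each $k\ge1$. Then there is a Cantor set $X\subset Y$ such that, for every $k$, no $k$-tuple of distinct points of $X$ lies in $R_k$ (19.1).
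\end{itemize}

We equip $A$ with a standard Borel structure. In cases ii) and iii) it is that of the norm topology. In case i) we regard $A$ as a subset of the separable Hilbert space $L^2(N)$; it is a Borel subset, being the union of its norm balls of integer radius, which are closed. In all three cases the following hold.
\begin{itemize}
\item Multiplication $A\times A\to A$ and the maps $\ell,\rho:A\to\cU$ are Borel.
\item There is a countable set $\Phi$ of Borel linear functionals which separates the points of $A$.
\item The inclusion into $A$ of a test subalgebra, with its norm topology, is Borel.
\end{itemize}
This is clear in cases ii) and iii). In case i), multiplication is continuous for the $2$-norm on bounded sets, and $\ell$ and $\rho$ are isometric for the $2$-norms. For $\Phi$ one takes the inner products with a dense sequence of $L^2(N)$. Finally, the $2$-norm is dominated by the operator norm.

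\begin{lem}\label{lem:analytic}
For each $k\ge1$ the set
\[
Z_k=\Big\{(t_1,\dots,t_k;x_1,\dots,x_k)\in\cU^k\times A^k:\ \sum_{i=1}^kt_i\,dx_i=0\text{ in }\Omega\Big\}
\]
is analytic.
\end{lem}
\begin{proof}
A point $(t;x)$ lies in $Z_k$ if and only if for some $m$ there are $s\in\cU^m$ and $y,z\in A^m$ such that
\begin{equation}\label{eq:witness}
\sum_{i=1}^kt_i\otimes x_i=\sum_{j=1}^mb_2(s_j\otimes y_j\otimes z_j)
\end{equation}
in $\cU\otimes A$. An element of $\cU\otimes A$ is zero as soon as it is killed by $1\otimes\phi$ for all $\phi\in\Phi$; to see this, write it with linearly independent first factors. Hence \eqref{eq:witness} is equivalent to the following countable system of equations in $\cU$:
\[
\sum_{i=1}^k\phi(x_i)t_i=\sum_{j=1}^m\big(\phi(z_j)s_j\ell(y_j)-\phi(y_jz_j)s_j+\phi(y_j)s_j\rho(z_j)\big)\qquad(\phi\in\Phi).
\]
Its solutions form a Borel subset of $\cU^k\times A^k\times\cU^m\times A^{2m}$. The set $Z_k$ is the union over $m$ of the projections of these Borel sets.
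\end{proof}

\subsection{Derivations determined by countably many values}

\begin{prop}\label{prop:auto}
Let $B\subset A$ be a test subalgebra. Assume that there is a countable subset $C\subset A$ such that the image of $\Omega_B$ in $\Omega/\Omega_C$ has dimension zero. Then the restriction to $B$ of any derivation $\delta:A\to\cU$ is continuous from the norm topology to the measure topology.
\end{prop}
\begin{proof}
Adding $0$ to $C$ and allowing repetitions, write $C=\{c_1,c_2,\dots\}$. Let $P_n$ be the set of projections $p\in M$ with $\tau(p)>1-1/n$. The projections form a closed subset of $\cU$ on which $\tau=\rk$ is lower semicontinuous, so $P_n$ is Borel. Let $W_n\subset B\times\cU$ be the set of pairs $(x,\xi)$ for which there exist $m\ge1$, $p\in P_n$ and $t_1,\dots,t_m\in\cU$ such that
\begin{equation}\label{eq:graph}
p\,dx=\sum_{j=1}^mt_j\,dc_j\qquad\text{and}\qquad p\,\xi=\sum_{j=1}^mt_j\,\delta(c_j).
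\end{equation}
The first condition is analytic in $(x,p,t)$, by Lemma \ref{lem:analytic}. The second is closed in $(\xi,p,t)$, as the $\delta(c_j)$ are fixed elements of $\cU$. Hence $W_n$ is analytic, by (D1).

We claim that the graph of $\delta|_B$ is $\bigcap_nW_n$. Let $x\in B$ and $n\geq 1$. The class of $dx$ in $\Omega/\Omega_C$ has rank zero. By Lemma \ref{lem:dim} i), there is $p\in P_n$ with $p\,dx\in\Omega_C$, so the first equation of \eqref{eq:graph} holds for suitable $t_j$. Applying $f_\delta$ to it, we get the second equation with $\xi=\delta(x)$. Thus $(x,\delta(x))\in W_n$. Conversely, let $(x,\xi)\in W_n$. Applying $f_\delta$ to the first equation and subtracting the second, we obtain $p(\delta(x)-\xi)=0$, whence $\rk(\delta(x)-\xi)<1/n$. If this holds for all $n$, then $\xi=\delta(x)$. The claim is proved.

So $\delta|_B$ is a homomorphism between the additive Polish groups $B$ and $\cU$ whose graph is analytic. By (D2), it is continuous.
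\end{proof}

\begin{cor}\label{cor:infinite}
Let $B\subset A$ be a test subalgebra such that $\dim(H\cap\Omega_B)>0$. Then for every countable subset $C\subset A$, the image of $\Omega_B$ in $\Omega/\Omega_C$ has infinite dimension.
\end{cor}
\begin{proof}
Call this image $E$, and suppose that $\dim E<\infty$. The module $E$ is the directed union of the images of the modules $\Omega_F$, for $F\subset B$ finite. Hence there is a countable subset $C'\subset B$ such that the image of $\Omega_{C'}$ has dimension $\dim E$. By additivity, and because $\dim E$ is finite, the image of $\Omega_B$ in $\Omega/\Omega_{C\cup C'}$ has dimension zero. By Proposition \ref{prop:auto} every derivation $A\to\cU$ is continuous on $B$, and by Corollary \ref{cor:cont} it is inner on $B$. Lemma \ref{lem:inner} now gives $\dim(H\cap\Omega_B)=0$, a contradiction.
\end{proof}

\begin{rem}\label{rem:witness}
In case i), the elements $y_j$ and $z_j$ of \eqref{eq:witness} range over the whole von Neumann algebra, even when the $x_i$ belong to a test subalgebra. It is for this reason that we need both a standard Borel structure on $A$ and the norm topology on its test subalgebras.
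\end{rem}

\section{Generic elements}\label{sec:generic}

The results of this section are needed only for Theorem \ref{thm:intro2}.

\begin{lem}\label{lem:pencil}
Let $\omega$ and $\eta$ be elements of a $\cU$-module. Then $\rk(\omega+z\eta)\ge\rk(\eta)$ for all but countably many $z\in\C$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:rows} we may assume that $\omega,\eta\in\cU^2$. Put $q=\eta\eta^+$ and $c=q\omega\eta^+\in q\,\cU q$. Then $\tau(q)=\rk(\eta)$ and $q(\omega+z\eta)\eta^+=c+zq$. Hence
\[
\rk(\omega+z\eta)\ge\rk(c+zq)=\tau(q)-\dim K_z,\qquad K_z=\{t\in\cU q:tc=-zt\}.
\]
The submodules $K_z$ are eigenspaces of a $\C$-linear endomorphism of $\cU q$, so their sum is direct. Their dimensions therefore add up to at most one, and only countably many are positive.
\end{proof}

For the rest of the section we assume that $N$ is a factor, and we fix a test subalgebra $B$ such that $\iota(B)$ is weakly dense in $N$ and $\dim(H\cap\Omega_B)>0$. We give $B$ the norm topology. If $C\subset B$ is countable and $x\in B$, we write $r_C(x)$ for the rank of the class of $dx$ in $\Omega/\Omega_C$.

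\begin{lem}\label{lem:generic}
Let $C\subset B$ be countable. Then $\{x\in B:r_C(x)<1\}$ is meager.
\end{lem}
\begin{proof}
Enlarging $C$ can only decrease $r_C$. So we may assume that $C$ spans a unital $*$-subalgebra $B_0$ with $\iota(B_0)$ weakly dense in $N$. Fix $0<\epsilon<1$.

We first find $y\in B$ with $r_C(y)>1-\epsilon$. By Corollary \ref{cor:infinite}, there are $x_1,\dots,x_m\in B$ such that the classes $\omega_i$ of the $dx_i$ generate a submodule $E\subset\Omega/\Omega_C$ with $\dim E\ge1$. Let $f:E\to\cU^mq$ be as in Lemma \ref{lem:rows}. Since $M$ is a factor and $\tau(q)\ge1$, comparison of projections gives a row $v\in\cU^mq$ with $vv^*=1$. Write $v=\sum_it_if(\omega_i)$ with $t_i\in\cU$. The linear span $S$ of the products $\ell(a)\rho(b)$ with $a,b\in B_0$ is dense in $L^2(M)$, hence in $\cU$. Because $\rk(v)=1$ and $\rk$ is lower semicontinuous, there are $s_i=\sum_j\ell(a_{ij})\rho(b_{ij})\in S$ such that
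\[
\rk\Big(\sum_is_i\omega_i\Big)=\rk\Big(\sum_is_if(\omega_i)\Big)>1-\epsilon.
\]
Put $y=\sum_{i,j}a_{ij}x_ib_{ij}\in B$. By the Leibniz rule, $dy\equiv\sum_is_i\,dx_i$ modulo $\Omega_C$. Hence $r_C(y)>1-\epsilon$; in particular $y\ne0$.

Now let $T=\{x\in B:r_C(x)<1-\epsilon\}$. By Lemma \ref{lem:dim} i), $x\in T$ if and only if $p\,dx\in\Omega_C$ for some projection $p$ with $\tau(p)>\epsilon$. So $T$ is analytic, by Lemma \ref{lem:analytic}, and has the Baire property. By Lemma \ref{lem:pencil}, it meets each line $x+\C y$ in a countable set. Writing $B$ as the product of a closed hyperplane and $\C y$ and applying (D3), we see that $T$ is meager. To finish, take the union over $\epsilon=1/2,1/3,\dots$.
\end{proof}

\begin{prop}\label{prop:generic}
For $k\ge1$ let $R_k\subset B^k$ be the set of tuples $(x_1,\dots,x_k)$ such that $dx_1,\dots,dx_k$ are linearly dependent over $\cU$. Then $R_k$ is meager.
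\end{prop}
\begin{proof}
By Lemma \ref{lem:analytic} each $R_k$ is analytic, so it has the Baire property. By Lemma \ref{lem:dim} i) we have $R_1=\{x:r_\emptyset(x)<1\}$, which is meager by Lemma \ref{lem:generic}. Let $k>1$ and assume that $R_{k-1}$ is meager. Let $(x_1,\dots,x_{k-1})\notin R_{k-1}$ and put $C=\{x_1,\dots,x_{k-1}\}$. Then $(x_1,\dots,x_{k-1},x)\in R_k$ if and only if the class of $dx$ in $\Omega/\Omega_C$ has nonzero annihilator, that is, if and only if $r_C(x)<1$. This section of $R_k$ is meager by Lemma \ref{lem:generic}. Hence $R_k$ is meager, by (D3).
\end{proof}

\section{Main results}\label{sec:main}

\begin{thm}\label{thm:main}
Let $A$ be a von Neumann algebra with separable predual and a faithful normal tracial state, or a separable unital $C^*$-algebra with a tracial state, or the $\ell^1$-algebra of a countable group. Then $\bet_1(A)\in\{0,\infty\}$.
\end{thm}
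\begin{proof}
Assume that $\bet_1(A)=\dim H>0$. The test subalgebras form a directed family whose union is $A$, so $H$ is the directed union of the submodules $H\cap\Omega_B$. Hence $\dim(H\cap\Omega_B)>0$ for some test subalgebra $B$. Corollary \ref{cor:infinite}, with $C=\emptyset$, shows that $\dim\Omega=\infty$. By \eqref{eq:betti}, $\bet_1(A)=\infty$.
\end{proof}

\begin{cor}\label{cor:groups}
Let $G$ be a countable group with $0<\bet_1(G)<\infty$, and let $A$ be $\ell^1(G)$, $C^*(G)$, $C^*_\red(G)$ or $LG$, with the canonical trace. Then $\bet_1(A)\ne\bet_1(G)$.
\end{cor}
\begin{proof}
Because $G$ is countable, both $C^*$-algebras are separable and $LG$ has separable predual. So Theorem \ref{thm:main} applies to each of the four algebras.
\end{proof}

The first $L^2$-Betti number of a finitely generated group is finite. Thus if $G$ is finitely generated, \eqref{intro:question} can hold only when both sides are zero.

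\begin{thm}\label{thm:cantor}
Let $A$ be as in Theorem \ref{thm:main}, and assume that $N$ is a factor. If $\bet_1(A)=0$, then every derivation $A\to\cU$ is inner. Otherwise there is a Cantor set $X\subset A$, for the norm topology, such that every function $X\to\cU$ extends to a derivation of $A$. The two conclusions exclude each other.
\end{thm}
\begin{proof}
The first assertion is part of Lemma \ref{lem:inner}. Assume that $\bet_1(A)>0$. As in the proof of Theorem \ref{thm:main}, choose a test subalgebra $B$ with $\dim(H\cap\Omega_B)>0$. Enlarging $B$ if necessary, we may assume that $\iota(B)$ is weakly dense in $N$. By Proposition \ref{prop:generic} and (D4), there is a Cantor set $X\subset B$ such that the elements $dx$, $x\in X$, are linearly independent over $\cU$. They form a basis of $\Omega_X$. Thus any function $\psi:X\to\cU$ determines a linear map $\Omega_X\to\cU$ which sends $dx$ to $\psi(x)$. By self-injectivity this map extends to $\Omega$, and the corresponding derivation extends $\psi$.

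Finally, suppose that a set $X$ as in the statement exists. Then there are at least $2^{2^{\aleph_0}}$ derivations $A\to\cU$. As $\cU$ is a Polish space, at most $2^{\aleph_0}$ of them are inner.
\end{proof}

\end{document}
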